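\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{Claim}{Claim}
\numberwithin{equation}{section}
\def\Mod{{\rm Mod}}
\def\M{\mathcal M}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\eps{\varepsilon}

\begin{document}

\title{The shortening argument for the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all homomorphisms from a finitely presented group to the mapping class group of a surface. Each one is obtained from one of finitely many by logarithmically many moves of finitely many types. The moves are bends and orbifold automorphisms, applied on subsurfaces. For homomorphisms into a fixed finite index subgroup, bending along finitely many splittings is enough. It follows that any fixed system of equations over the mapping class group, when solvable, has a solution whose length is linear in the length of the coefficients.
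\end{abstract}

\maketitle

\section{Introduction}

Fix a connected orientable surface $S$ of genus $g$ with $p$ punctures, where $3g-3+p\ge1$, and fix a word length $|\cdot|$ on $\Mod(S)$. Let $X$ be a finite simplicial $2$-complex with a subcomplex $X_0$. A \emph{cocycle} assigns an element $a(xy)\in\Mod(S)$ to each oriented edge, so that $a(yx)=a(xy)^{-1}$, and $a(xy)a(yw)=a(xw)$ on each triangle. Write $\|a\|$ for the maximum of $|a(e)|$ over all edges, and $\|a\|_0$ for the maximum over the edges of $X_0$. Cocycles encode homomorphisms $\pi_1X\to\Mod(S)$. Cocycles with prescribed values on $X_0$ encode solutions of equations with coefficients.

We use two kinds of moves on cocycles; the precise definitions are in Section 2. A \emph{bend} cuts the associated flat bundle along a track in $X$ and reglues it by a mapping class that commutes with the holonomy of the track. The track may cross itself where the two regluings have disjoint supports. A \emph{modular move} applies when, over some part of $X$, the holonomy preserves a subsurface $U$ and its restriction to $U$ factors through a finite-by-orbifold group. It precomposes that restriction with an automorphism of the orbifold and changes nothing outside $U$. Moves are reversible and do not alter the values on $X_0$. The \emph{type} of a move records the track, or the part of $X$ and the automorphism. It does not record the subsurface or the regluing map. Let $\Gamma_0$ be the finite index normal subgroup of $\Mod(S)$ described in Section 3.

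\begin{mainthm}
There are a constant $K$ and a finite list of types of moves, depending only on $S$, $X$ and $X_0$, with the following property. Every cocycle $a$ can be carried, by at most $K\log(2+\|a\|)$ moves of these types, to a cocycle $a'$ with
\[\|a'\|\le K(1+\|a\|_0).\]
If $a$ takes values in $\Gamma_0$, this can be done using only bends along embedded tracks.
\end{mainthm}

Suppose that $G=A*_CB$ or $G=A*_C$, that $f\colon G\to\Mod(S)$ is a homomorphism, and that $z$ centralizes $f(C)$. To \emph{bend} $f$ by $z$ is to conjugate $f|_B$ by $z$, or to multiply the image of the stable letter by $z$. For a group with a fixed finite generating set, let $\|f\|$ be the largest length of the image of a generator.

\begin{corollary}\label{bending}
Let $G$ be finitely presented. There are a constant $K$, finitely many nontrivial one-edge splittings of $G$ over finitely generated subgroups, and finitely many homomorphisms $f_1,\dots,f_r\colon G\to\Mod(S)$ such that every $f\colon G\to\Gamma_0$ is obtained from some $f_i$ by conjugation and at most $K\log(2+\|f\|)$ bends along these splittings.
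\end{corollary}

The intermediate homomorphisms take values in $\Mod(S)$. The corollary fails if $\Gamma_0$ is replaced by $\Mod(S)$; see Section 7. The next two statements concern the whole group.

\begin{corollary}\label{linear}
Let $\Sigma(x_1,\dots,x_m;c_1,\dots,c_l)=1$ be a finite system of group equations. There is a constant $K=K(\Sigma,S)$ such that, for all $c_1,\dots,c_l\in\Mod(S)$ for which the system has a solution in $\Mod(S)$, it has a solution with
\[\max_i|x_i|\le K\bigl(1+\max_j|c_j|\bigr).\]
\end{corollary}

\begin{corollary}\label{rigid}
Every finitely presented group $G$ has a finite index subgroup $G_0$ and finitely many finitely generated subgroups $C_1,\dots,C_r$, each the edge group of a nontrivial splitting of $G_0$, with the following property. Only finitely many conjugacy classes of homomorphisms $f\colon G\to\Mod(S)$ are such that $f(G_0),f(C_1),\dots,f(C_r)$ all have finite centralizer.
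\end{corollary}

Our motivation comes from Liang \cite{Liang}. He proved that a finite subgroup of $\Mod(S)$ with two distant almost fixed points in the curve complex has infinite centralizer. He then proposed to bend by such centralizers in order to run the shortening argument of Rips and Sela \cite{RS} on ${\rm Hom}(G,\Mod(S))$. The Main Theorem carries this out. It plays the role that Makanin--Razborov diagrams play over free, hyperbolic and toral relatively hyperbolic groups \cite{Sela,WR,Al,Groves}. The use of bends in this subject goes back to Alibegovi\'c \cite{Al}. Unlike those diagrams, our description does not include a tree of limit quotients. It also requires $G$ to be finitely presented, and its constants are not effective.

For mapping class groups, Bowditch \cite{Bow2} and Dahmani and Fujiwara \cite{DF} proved finiteness theorems for purely pseudo-Anosov subgroups. Behrstock, Dru\c tu and Sapir \cite{BDS} showed that a group with infinitely many non-conjugate homomorphisms to $\Mod(S)$ virtually acts on a tree without a fixed point. Groves and Hull \cite{GH} shorten homomorphisms with respect to one acylindrical action. Ohana \cite{Oh} treats a class of hierarchically hyperbolic groups that excludes mapping class groups. Shortening arguments involving several trees were developed for automorphism groups by Sela \cite{Sela2} and Fioravanti \cite{Fi}. For the single equation $xc_1x^{-1}=c_2$, Corollary \ref{linear} is the linear conjugator theorem of Masur and Minsky \cite{MM2} and Tao \cite{Tao}.

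The difficulty is that a long cocycle can be long in many subsurfaces at once, and shortening it in one of them disturbs the others. We attach an $\R$-tree to each sequence of subsurfaces, as in \cite{BDS}. The part of $X$ that is visible in these trees is a union of finite immersed complexes, and these cross only where their subsurfaces are disjoint. On each complex we make the cocycle arbitrarily short in the corresponding tree. This may lengthen it in smaller subsurfaces, but nowhere else, so we can work downwards in complexity.

Section 2 defines the moves and Section 3 collects facts about $\Mod(S)$. In Section 4 we build the trees and prove a version of Liang's theorem for their arc stabilizers. Section 5 contains the key lemma, which shortens in one tree. Section 6 proves the Main Theorem, and Section 7 proves the corollaries.

\section{Patches and moves}

A \emph{domain} is an isotopy class of connected essential subsurfaces of $S$, other than a pair of pants. Annuli and $S$ itself are allowed. Two different domains are disjoint, nested or overlapping. A cocycle $a$ defines a flat principal $\Mod(S)$-bundle over $X$ with a frame at each vertex, in which $a(xy)$ is the transport from $y$ to $x$. Domains, markings and mapping classes can be transported in this bundle. Over an edge or a triangle we identify all the fibers.

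A \emph{patch} $A$ consists of the following data:
\begin{itemize}
\item finitely many disjoint closed intervals, called \emph{rungs}, in the interiors of edges not in $X_0$;
\item for each triangle, a partition of the rungs on its boundary into pairs and triples, where the rungs in one part lie on different sides.
\end{itemize}
The convex hull of a part is a quadrilateral or a hexagon, called a \emph{tile}. Gluing the tiles along the rungs gives a finite $2$-complex, also denoted $A$, which maps to $X$. Its boundary $\partial A$ consists of the endpoints of the rungs and the sides of tiles that are not rungs. The patch is \emph{embedded} if the tiles in each triangle are disjoint. It is a \emph{track} if it is a product $\tau\times[0,1]$, where $\tau$ is a connected graph and the rungs are fibers. A patch $B$ lies \emph{inside} $A$ if it is embedded in the complex $A$, with rungs contained in rungs. There are countably many patches up to combinatorial equivalence.

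A \emph{domain over $A$} is a parallel family $U$ of domains over $A$ such that any two tiles that meet in a triangle carry disjoint domains. Choose frames at the vertices of $A$. Restricting transports to $U$ then gives a cocycle on $A$ with values in $\Mod(U)$, which we call the \emph{$U$-holonomy}.

A \emph{surgery} along $(A,U)$ is given by a \emph{label} $z(\rho)$, supported in $U$, for each oriented rung $\rho$. Reversing a rung must invert its label, and the product of the labels around each tile must be trivial. If $\rho_1,\dots,\rho_r$ are the rungs on $e$, in order, the result of the surgery is
\begin{equation}\label{surgery}
a'(e)=z(\rho_1)\cdots z(\rho_r)\,a(e).
\end{equation}

\begin{lemma}\label{local}
Formula \eqref{surgery} defines a cocycle, and a surgery can be undone by a surgery along the same patch.

Suppose $U$ is a domain over $A$, and perform a surgery along $(B,U|_B)$, where $B$ lies inside $A$. Then $U$ is still a domain over $A$, and its holonomy changes only by inserting the labels along the rungs of $B$. A sequence of such surgeries changes $a$ by a formula \eqref{surgery} in which the $\rho_i$ are the rungs of $A$ and each $z(\rho_i)$ is supported in the domain over $\rho_i$.
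\end{lemma}

\begin{proof}
In each tile draw a segment or a tripod joining the midpoints of its rungs, in general position. Cut the bundle along these, and reglue along the leg that ends on $\rho$ by $z(\rho)$. The monodromy around the center of a tripod is trivial by assumption. Around a crossing it is a commutator of elements with disjoint supports. So the new bundle is flat. Its cocycle is $a'$, and the regluing can be reversed.

For the second part, a regluing map met in a tile of $A$ either belongs to that tile and is supported in $U$, or is supported in a disjoint domain and is the identity on $U$. Along an edge of $X$, regluings occur only within the rungs of $A$.
\end{proof}

A \emph{bend} is a surgery along a track, and its type is the track. Its labels form a parallel family, so they amount to one element that commutes with the holonomy of the track.

A \emph{modular type} consists of a connected patch $B$, a group $V$, and two $V$-valued cocycles $q,q'$ on $B$. We require that the quotient of $V$ by a finite normal subgroup be the fundamental group of a compact hyperbolic $2$-orbifold. We also require that $q=q'$ on $\partial B$, and that $q'$ be cohomologous to $\alpha\circ q$ for an automorphism $\alpha$ of $V$ inducing a mapping class of the orbifold. A surgery along $(B,U)$ is a \emph{modular move} of this type if, for some frames and some homomorphism $F\colon V\to\Mod(U)$, it changes the $U$-holonomy from $F\circ q$ to $F\circ q'$. There are countably many types of moves.

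\section{$\Mod(S)$: basic definitions}

For a domain $U$, let $C(U)$ be its curve graph and let $d_U$ be the distance between projections to $C(U)$. A curve \emph{cuts} $U$ if its projection is nonempty. If $U$ is not an annulus, we treat its boundary components as punctures when we form $\Mod(U)$ and the marking graph $\M(U)$. We write $W\subset U$ if $W$ is a domain of this punctured surface, possibly $U$ itself. The \emph{level} of $U$ is $3g'-3+p'$, where $g'$ and $p'$ are its genus and number of punctures. Annuli have level $0$. Markings of $S$ project coarsely Lipschitz to markings of $U$.

For markings $x,y$ of $U$, we write $[x,y]$ for a geodesic in $C(U)$ between base curves. Put $[r]_L=r$ if $r\ge L$, and $[r]_L=0$ otherwise. The letter $\kappa$ denotes constants that depend only on $S$. We use the following results.

\begin{enumerate}
\item[(F1)] Each $C(U)$ is $\delta$-hyperbolic \cite{MM1}. For non-annular $U$, the action of $\Mod(U)$ on it is acylindrical \cite{Bow1}. For an annulus, $C(U)$ is a line up to an additive error. Its stabilizer acts by translations, and the Dehn twist translates by $1$ \cite[\S2.4]{MM2}.
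\item[(F2)] There is $M$ such that, if $W\subsetneq U$ and every vertex of a geodesic of $C(U)$ cuts $W$, then the geodesic projects to a set of diameter at most $M$ in $C(W)$ \cite[Theorem 3.1]{MM2}. Note that two curves of $U$ that do not cut $W$ are at distance at most $2$.
\item[(F3)] If $U$ and $W$ overlap, then $\min\{d_U(x,\partial W),d_W(x,\partial U)\}\le\kappa$ for every marking $x$ \cite{Be}.
\item[(F4)] For every $L\ge L_0$, the distance $d_{\M(U)}(x,y)$ agrees with $\sum_{W\subset U}[d_W(x,y)]_L$ up to additive and multiplicative errors depending only on $L$ and $S$ \cite[Theorem 6.12]{MM2}.
\item[(F5)] Any $x,y\in\M(U)$ are joined by a \emph{hierarchy path} \cite{MM2}. This is a uniform quasigeodesic whose projection to each $C(W)$ is a uniform unparametrized quasigeodesic. It passes through a marking containing $\partial W$ whenever $d_W(x,y)$ is large.
\item[(F6)] Finite subgroups of $\Mod(U)$ have bounded order. If a finite subgroup moves a marking $x$ by at most $r$, then it moves some marking within $\kappa(r+1)$ of $x$ by at most $\kappa$. Indeed, $\Mod(U)$ acts properly and coboundedly on an injective metric space \cite{HHP}. There the intersection of the $r$-balls about an orbit of diameter $r$ is injective, so it contains a fixed point \cite[Proposition 1.2]{Lang}.
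\item[(F7)] There is a finite index normal subgroup $\Gamma_0$ of $\Mod(S)$ with the following properties. For $g\in\Gamma_0$ and a domain $U$, either $gU=U$ or $gU$ overlaps $U$ \cite[\S5]{BBF}. For non-annular $U$, the stabilizer of $U$ in $\Gamma_0$ fixes each boundary component of $U$ and has torsion-free image in $\Mod(U)$. The latter holds once $\Gamma_0$ acts trivially on $H_1(S;\Z/3)$ \cite{Iv}.
\end{enumerate}

\begin{lemma}\label{quad}
Let $p,p',q,q'\in\M(U)$. If $[p,p']$ and $[q,q']$ are sufficiently far apart, in terms of $S$ alone, then
\[d_{\M(U)}(p,p')\le\kappa\bigl(d_{\M(U)}(p,q)+d_{\M(U)}(p',q')+1\bigr).\]
\end{lemma}

\begin{proof}
If $W\subsetneq U$ and $d_W(p,p')>M$, then (F2) gives $d_W(q,q')\le M$. Hence $d_W(p,p')\le d_W(p,q)+d_W(p',q')+\kappa$. The same inequality holds for $W=U$, because $[p,p']$ lies in the $2\delta$-neighborhood of $[p,q]\cup[p',q']$. Now apply (F4), with a larger threshold on the left.
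\end{proof}

From now on, $\Gamma$ is either $\Mod(S)$ or $\Gamma_0$. For non-annular $U$, let $\Gamma_U$ be the image in $\Mod(U)$ of the stabilizer of $U$ in $\Gamma$. It has finite index. Let $\widetilde P$ be the group of mapping classes of $U$ relative to its boundary whose extension by the identity lies in $\Gamma$. Its image $P$ in $\Gamma_U$ is a normal subgroup of finite index. The kernel of $\widetilde P\to P$ has finite index in the central group $\Z^b$ of boundary twists. The group $\Gamma_U$ acts on $\widetilde P$ by conjugation.

\begin{lemma}\label{section}
There is a $\Gamma_U$-equivariant set-theoretic section $s\colon P\to\widetilde P$ with $|s(g)|\le\kappa(|g|+1)$ and the following property. For each $r$, the products $s(g_1)^{\pm1}\cdots s(g_r)^{\pm1}$ that map to $1\in P$ form a finite set.
\end{lemma}

\begin{proof}
The fractional Dehn twist coefficients give a quasimorphism $c\colon\widetilde P\to\R^b$ \cite{Mal,IK}. It is natural under homeomorphisms of $U$, and multiplying by a boundary twist $v\in\Z^b$ adds $v$ to $c$. Choose a bounded fundamental domain in $\R^b$ for the kernel of $\widetilde P\to P$. If $\Gamma=\Mod(S)$, take $[0,1)^b$, which is invariant under permutations. If $\Gamma=\Gamma_0$, no permutations occur, by (F7). Let $s(g)$ be the lift of $g$ for which $c$ lies in this domain. Then $s$ is equivariant.

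Lifting a word for $g$ letter by letter gives a lift with $|c|\le\kappa(|g|+1)$, and this gives the length bound. The products in the statement are boundary twists on which $c$ is bounded in terms of $r$.
\end{proof}

\section{Limit trees and their centralizers}

Fix a nonprincipal ultrafilter $\omega$, a sequence $\lambda_n\to\infty$, and a base marking $o$. Until the end of the proof of Proposition \ref{shrink}, the words marking, curve, domain and mapping class refer to $\omega$-classes of sequences. A sequence of numbers is \emph{bounded} if it is bounded on an $\omega$-large set. Put
\[D_U(x,y)=\lim_\omega \frac{d_{\M(U_n)}(x_n,y_n)}{\lambda_n},\qquad D=D_S.\]
A marking or mapping class is \emph{moderate} if its distance from the base point is $O(\lambda_n)$. A domain is moderate if it is the image of a constant domain under a moderate element of $\Gamma^\omega$.

For an annulus $U$, put $t_U(x,y)=\lim_\omega d_U(x,y)/\lambda_n$. For other $U$, a \emph{chain} from $x$ to $y$ is a finite sequence of markings of $U$, starting at $x$ and ending at $y$, in which each consecutive pair $(p,q)$ is declared to be a \emph{step} or a \emph{jump}. A step costs $D_U(p,q)$. A jump costs nothing, but is allowed only if $d_U(p,q)$ is bounded. Let $t_U(x,y)\in[0,\infty]$ be the infimal cost of a chain. This is an equivariant family of pseudo-metrics.

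For moderate $U$, let $T_U$ be the metric space obtained from the moderate markings of $U$ by identifying points at $t_U$-distance $0$. For an annulus it is a line. These trees and the next two lemmas are essentially due to Behrstock, Dru\c tu and Sapir \cite[\S4]{BDS}. We give proofs for the present definition.

\begin{lemma}\label{tree}
If a marking $m$ projects to within bounded distance of $[x,y]\subset C(U)$, then $t_U(x,y)=t_U(x,m)+t_U(m,y)$. The space $T_U$ is an $\R$-tree, and hierarchy paths map onto its arcs.
\end{lemma}

\begin{proof}
This is clear for annuli. Otherwise, take a chain of finite cost from $x$ to $y$, and subdivide its steps so that each costs at most $\eps$. By hyperbolicity, $m$ is at bounded distance from $[p,q]$ for some step $(p,q)$, possibly a trivial one. By (F5) there is a marking $m'$ with $d_U(m,m')$ bounded and $D_U(p,m'),D_U(m',q)\le\kappa\eps$. So $t_U(x,m)+t_U(m,y)$ exceeds the cost of the chain by at most $2\kappa\eps$. This proves additivity.

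Since $t_U\le D_U$, hierarchy paths map continuously, and hence onto geodesics. Finite subsets of $C(U)$ are approximated by trees, so additivity gives the four point condition.
\end{proof}

\begin{lemma}\label{formula}
For moderate markings $x,y$ of $S$,
\[\kappa^{-1}D(x,y)\le\sum_U t_U(x,y)\le\kappa D(x,y).\]
\end{lemma}

\begin{proof}
Fix $L\ge\max(2L_0,4M)$. For a sequence $\mathcal W=(\mathcal W_n)$ of sets of domains, put
\[\mu(\mathcal W)=\lim_\omega\lambda_n^{-1}\sum_{W\in\mathcal W_n}[d_W(x_n,y_n)]_L .\]
This is finitely additive. By (F4) its total mass $\|\mu\|$ is comparable to $D(x,y)$. For a finite set $F$ of curves of $U$, let $N(U,F)$ consist of the $W\subset U$ that are cut by every curve of $F$. For an annulus, $N(U,F)=\{U\}$. Put $\mu_U=\inf_F\mu(N(U,F))$.

We first show that $\sum_U\mu_U=\|\mu\|$. Suppose $U$ is not an annulus and $\partial U'$ cuts $U$. A curve in the projection of $\partial U'$ to $U$ cuts no domain contained in both $U$ and $U'$. Hence, given finitely many distinct domains $U$, we can choose the sets $F$ so that the $N(U,F)$ are disjoint. This gives $\sum\mu_U\le\|\mu\|$.

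Conversely, each $W\subset U$ outside $N(U,F)$ lies in one of finitely many proper subdomains of $U$. These are the annuli about the curves of $F$ and the complementary components of the individual curves. Start with $S$ and go down one level at a time, choosing each $F$ nearly optimal. This covers all domains by finitely many sets $N(U,F)$, with distinct $U$, whose total mass is at most $\sum\mu_U+\eps$.

It remains to compare $\mu_U$ with $t_U(x,y)$. They are equal for annuli, so let $U$ be non-annular.

Given $F$, take a hierarchy path from $x$ to $y$ in $\M(U)$ and a large uniform constant $R$. For each $\alpha\in F$, jump over the part of the path between its first and last visits to the $R$-neighborhood of $\alpha$ in $C(U)$. Let $(p_i,q_i)$ be the remaining subpaths. If $W\subset U$ is not in $N(U,F)$, then $d_W(p_i,q_i)\le M$ by (F2). For the other $W$, (F5) gives $\sum_i[d_W(p_i,q_i)]_{L'}\le\kappa[d_W(x,y)]_L$, for a uniform $L'>M$. By (F4), $t_U(x,y)\le\kappa\mu(N(U,F))$.

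Given a chain, project its points to $\gamma=[x,y]$. Let $F$ be the set of vertices of $\gamma$ within $R$ of these projections, where now $R$ is much larger than $\delta$ and than the lengths of all the jumps. Suppose $W\in N(U,F)$, $W\neq U$ and $d_W(x,y)\ge L$. Some vertex $v$ of $\gamma$ does not cut $W$, and $v\notin F$. So there is a step $(p,q)$ for which $p$ projects far before $v$ and $q$ projects far after $v$. Then $[x,p]$ and $[q,y]$ stay far from $v$, and (F2) gives
\[d_W(p,q)\ge d_W(x,y)-2M\ge d_W(x,y)/2.\]
For $W=U$ we use the triangle inequality. By (F4), $\mu(N(U,F))$ is at most $\kappa$ times the cost of the chain.
\end{proof}

For the rest of this section, $U$ is a constant non-annular domain. Write $T=T_U$ and $t=t_U$, and let $\Lambda$ be the group of moderate elements of $\Gamma_U^\omega$. It acts on $T$, and its finite subgroups have bounded order.

We need one observation. Let $x,y$ be moderate markings with $t(x,y)>0$, and let $\gamma=[x,y]$. Each vertex of $\gamma$ has an image in $T$, by (F5). Suppose $g\in\Lambda$ moves the images of $x$ and $y$ by at most $\eta$, where $0\le\eta\le t(x,y)/100$. By Lemma \ref{tree}, the geodesics $[x,gx]$ and $[y,gy]$ map into the $\eta$-neighborhoods of $x$ and $y$. Points with different images in $T$ are at unbounded distance in $C(U)$. Thin quadrilaterals therefore give a \emph{shift} $\sigma_g\in\Z^\omega$ such that
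\begin{equation}\label{shift}
d_U\bigl(g\gamma(i),\gamma(i+\sigma_g)\bigr)\le\kappa
\end{equation}
whenever the image of $\gamma(i)$ is more than $3\eta$ from both ends. The next lemma is the usual stability argument; compare \cite{RS,GH}.

\begin{lemma}\label{stable}
\begin{enumerate}
\item Stabilizers of tripods in $T$ are finite.
\item There is $m\ge1$ with the following property. If $C\le\Lambda$ fixes an arc, or acts on a line by translations, then $g^m$ is central in $C$ and lies in $P^\omega$ for all $g\in C$. If $C$ is infinite, it has an element of infinite order.
\item Let $H\le\Lambda$. If the stabilizer in $H$ of an arc $I$ is infinite, it equals the stabilizer in $H$ of every subarc of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x,y,w$ represent the ends of the tripod. If $g$ fixes the tripod, then $[x,gx]$, $[y,gy]$ and $[w,gw]$ stay at unbounded distance from the coarse center of $x,y,w$ in $C(U)$. So $g$ moves this center by at most $\kappa$, and $|\sigma_g|\le\kappa$. By \eqref{shift} and acylindricity, there are boundedly many such $g$.

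(2) Given a finite subset of $C$, choose $x,y$ on the arc or the line so that the observation applies to its elements and their inverses. By \eqref{shift}, their commutators move the middle part of $\gamma$ by at most $\kappa$. By acylindricity, $C$ has boundedly many commutators. So $[C,C]$ is finite, and conjugacy classes in $C$ have size at most some uniform $N$. Take $m=N!\,[\Gamma_U:P]$. If $C$ is a torsion group, then it is locally finite, and hence finite.

(3) Let $C$ be the stabilizer in $H$ of a subarc. By (2), there is a central element of $C$ of infinite order that fixes $I$. By (1), its fixed subtree contains no tripod. The group $C$ preserves this subtree and fixes an arc of it, so $C$ fixes all of it.
\end{proof}

The following lemma is our substitute for the main theorem of \cite{Liang}. The count in its finite case is modeled on \cite[Lemma 2.1]{Liang}.

\begin{lemma}\label{central}
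Suppose a finitely generated subgroup $C\le\Lambda$ fixes two points $x,y\in T$. For every $\eps>0$ there is a moderate $z\in P^\omega$ that centralizes $C$ and satisfies $t(zx,y)<\eps$.
\end{lemma}

\begin{proof}
We may assume $x\ne y$. Choose a hierarchy path over the arc from $x$ to $y$, and let $\gamma$ be the corresponding geodesic of $C(U)$.

\emph{Case 1: $C$ is finite.} Parametrize the path at scale $\lambda_n$. Let $p$ represent the last time at which its image is $x$, and let $p'$ be a slightly later point. For $g\in C$, the geodesics $[p,gp]$ and $[p',gp']$ map to different points of $T$, so they are at unbounded distance. Lemma \ref{quad} gives $D_U(p,gp)\le\kappa D_U(p,p')$. Letting $p'$ tend to $p$, we get $D_U(p,gp)=0$. By (F6), the point $x$ is represented by a marking that $C$ moves a bounded amount. The same holds for $y$.

These two markings are at bounded distance from $go$ and $ho$, for some $g,h\in\Lambda$. For each $c\in C$, the elements $g^{-1}cg$ and $h^{-1}ch$ have bounded length, so they are constant. Thus $g^{-1}h$ lies in a constant coset of the centralizer of $C_1=g^{-1}Cg$. Since $P$ has finite index, $g^{-1}h=z_1w$, where $z_1\in P^\omega$ centralizes $C_1$ and $w$ is constant. Then $z=gz_1g^{-1}$ is as required, with $zx=y$.

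\emph{Case 2: $C$ is infinite.} By Lemma \ref{stable}, there is a central $g\in C\cap P^\omega$ of infinite order. By acylindricity, only finitely many powers of $g$ have shift bounded by a given constant. So we may replace $g$ by a power for which $\sigma_g$ is much larger than $\delta$ and the constants in Lemma \ref{quad}.

Choose $p,q$ on the path, with images in the interior of the arc and within $\eps/2$ of $x$ and $y$ respectively. By \eqref{shift}, the broken geodesics through the $\langle g\rangle$-orbits of $p$ and of $q$ are uniform quasigeodesics. Both are $g$-invariant, so they are uniformly close. Hence there is $k\in\Z^\omega$ such that $g^kp$ and $g^{k+1}p$ lie within $\kappa$ of $[g^{-1}q,q]$ and $[q,gq]$ respectively, and so within $\kappa$ of $\gamma$. In particular $t(g^kp,q)=0$.

Choose $q_0,q_1$ on the hierarchy path that are $\kappa$-close in $C(U)$ to $g^kp$ and $g^{k+1}p$. Lemma \ref{quad} gives
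\[D_U(g^kp,q_0)\le\kappa\bigl(D_U(p,gp)+D_U(q_0,q_1)\bigr)<\infty .\]
So $z=g^k$ is moderate. It centralizes $C$, and $t(zx,y)<\eps$.
\end{proof}

\section{The key lemma}

We now consider cocycles with moderate values in $\Gamma^\omega$, and moves of a fixed type whose labels are sequences. Being a move of a given type is a finite list of conditions, since the groups $V$ of Section 2 are finitely presented. So such a move is an ordinary move of that type for $\omega$-almost every $n$.

Let $U$ be a moderate domain over a patch $A$. A \emph{placement} is a choice of a point of $T_U$ over each vertex of $A$ that is parallel along $\partial A$. The \emph{length} of a rung is the distance between the points at its two ends, after transport along the rung. A placement remains a placement after surgeries inside $A$, by Lemma \ref{local}.

\begin{lemma}\label{key}
Given a placement on $A$ and $\eps>0$, there is a finite sequence of moves inside $A$, with moderate labels in $\Gamma^\omega$, after which every rung of $A$ has length less than $\eps$.

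If $\Gamma=\Gamma_0$ and each component of $A$ is embedded, then each of these moves is a composition of bends along embedded tracks, whose labels lie in $\Gamma_0^\omega$ when $U=S$.
\end{lemma}

\begin{proof}
By Lemma \ref{local} we can treat one component of $A$ at a time, so assume that $A$ is connected. Choose moderate frames at its vertices in which $U$ is constant, and write $T=T_U$. For non-annular $U$, the $U$-holonomy takes values in $\Lambda$. A moderate element $z\in P^\omega$ that centralizes the $U$-holonomy of a track defines a bend, with label $s(z)$. This label is moderate and parallel by Lemma \ref{section}.

\begin{Claim}\label{line}
Let $B$ be a patch inside $A$ whose $U$-holonomy lies in a group $V$ preserving a line $\ell\subset T$. Let $V^+$ be the subgroup acting on $\ell$ by translations. Suppose that the center of $V^+$ contains elements of $P^\omega$ with arbitrarily small positive translation length. Then, for any placement on $B$ with values in $\ell$, bends inside $B$ make all rungs of $B$ arbitrarily short.
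\end{Claim}

\begin{proof}
The signed lengths of the rungs form a real cocycle on $(B,\partial B)$, twisted by the orientation of $\ell$. The integral cocycles form a cocompact lattice in the space of such cocycles. So, if $z$ is a central element with small translation length $\eta$, the signed lengths are within $O(\eta)$ of $2\eta c$ for some integral cocycle $c$.

Put $|c(\rho)|$ points on each rung $\rho$. In each tile, join points of opposite signs by disjoint chords. The boundary of a regular neighborhood of the resulting graph is a union of disjoint two-sided tracks dual to $2c$, and their holonomy lies in $V^+$. Bend along each of them by a $V$-conjugate of $z^{\pm1}$, choosing the sign so that the signed lengths change by $-2\eta c$.
\end{proof}

If $U$ is an annulus, the same argument with $B=A$, $\ell=T$ and $z$ a power of the Dehn twist proves the lemma. From now on, $U$ is not an annulus.

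\smallskip
\emph{Step 1: cutting $A$ into pieces.} Let $H\le\Lambda$ be the holonomy group of $A$. Let $\mathcal H$ be the finite family of holonomy groups of the components of $\partial A$. All of these are finitely generated, and each member of $\mathcal H$ fixes a point of $T$. Finite subgroups of $H$ have bounded order. By Linnell's accessibility theorem \cite{Lin}, $H$ has a splitting over finite subgroups, relative to $\mathcal H$, whose vertex groups are finitely generated and have no further relative splitting over a finite subgroup.

We use Guirardel's theorem \cite[Theorem 5.1]{Gu} in the following form. Let a finitely generated group act minimally and nontrivially on an $\R$-tree, with a finite family of elliptic subgroups. Suppose that arc stabilizers satisfy the ascending chain condition, and that stabilizers of tripods and of unstable arcs are finite. Then either the group splits over a finite subgroup relative to the family, or the action is a graph of actions whose vertex actions are simplicial, axial or of Seifert type. \emph{Axial} means an action on a line with dense orbits. \emph{Seifert type} means that, modulo its kernel, the action is dual to an arational measured foliation on a compact $2$-orbifold. We count a Seifert action on a line as axial.

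By Lemma \ref{stable}, this theorem applies to the minimal subtree of every vertex group that does not fix a point of $T$, and it gives a graph of actions. Replace the simplicial vertex trees by their edges, and take the skeleton of the resulting transverse covering \cite[\S1]{Gu}. Use these skeleta to refine the splitting of $H$. We obtain a simplicial $H$-tree $\mathcal S$ in which the members of $\mathcal H$ are elliptic and every edge stabilizer fixes a point of $T$. Each vertex stabilizer $V$ either fixes a point of $T$, or has an axial or Seifert action on a subtree $Y\subset T$.

Map the universal cover of $A$ equivariantly to $\mathcal S$. Send each boundary component to a vertex, each rung to a geodesic, and each tile to a segment or a tripod. The preimages of the midpoints of the edges descend to finitely many disjoint tracks inside $A$. Thicken these, and add a collar of each component of $\partial A$, which is also a track. The holonomy of each of these tracks fixes a point of $T$. The rest of $A$ is a finite union of connected patches $B$, which we call \emph{pieces}. In suitable frames, the $U$-holonomy of a piece $B$ is a cocycle $q$ with values in one of the groups $V$. The holonomy of each component of $\partial B$ fixes a point of $T$.

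\smallskip
\emph{Step 2: shortening a piece.} We show that moves inside $B$ produce some placement on $B$ whose rungs are arbitrarily short.

If $V$ fixes a point of $T$, use the constant placement. If $V$ is axial, the holonomy of each component of $\partial B$ fixes a point of the line, so there is a placement with values in the line. Claim \ref{line} applies, by Lemma \ref{stable}(2).

Suppose that $V$ is of Seifert type, with orbifold $O$. The kernel of its action on $Y$ fixes a tripod, so it is finite.

\begin{Claim}\label{orbifold}
There are points $x_k\in Y$ and automorphisms $\alpha_k$ of $V$ such that $t(x_k,\alpha_k(g)x_k)\to0$ for all $g\in V$. Each $\alpha_k$ induces a mapping class of $O$ and restricts to a conjugation on every point stabilizer of $Y$.
\end{Claim}

\begin{proof}
This is the surface case of the shortening argument \cite{RS,WR}, and we recall the proof. Work equivariantly in a finite regular cover of $O$ by a surface. Take the preimage of a transversal of measure $\eta$. Prolong the leaves through its endpoints, through the singularities and through the preimages of the cone points, until they first meet it. Together with the boundary and the compact singular leaves, this gives an invariant decomposition into rectangles. The number of cells is bounded independently of $\eta$, and every edge has measure at most $\eta$.

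As $\eta\to0$, some equivariant combinatorial type recurs. The homeomorphisms between decompositions of this type give automorphisms of $\pi_1O$ whose displacements tend to $0$.

There are finitely many extensions of $\pi_1O$ by a given finite group, so a finite index subgroup of the mapping class group lifts to $V$. The point stabilizers are virtually cyclic and fall into finitely many conjugacy classes, which our homeomorphisms permute. So a further finite index subgroup acts on each of them by conjugation. Finally, we may pass to any finite index subgroup. Indeed, along a subsequence $\alpha_k=\beta_k\theta$, with $\theta$ fixed and $\beta_k$ in the subgroup, and the displacements of the $\beta_k$ also tend to $0$.
\end{proof}

We must realize these automorphisms by surgeries in $S$. Let $\mathcal V$ be the groupoid whose objects are the vertices of $B$, with a copy of $V$ as each set of morphisms. Let $\mathcal V_\partial$ be the subgroupoid generated by the values of $q$ on $\partial B$. Let $\mathcal A$ be the group of automorphisms of $\mathcal V$ that fix all objects, fix $\mathcal V_\partial$ pointwise, and induce mapping classes of $O$. The holonomy of each component of $\partial B$ fixes a point of $Y$, so each $\alpha_k$ extends to an element of $\mathcal A$.

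For $\alpha,\beta\in\mathcal A$, write $\alpha\sim\beta$ if there is a map $\zeta$ from $\mathcal V$ to the moderate elements of $\widetilde P^\omega$ that is trivial on $\mathcal V_\partial$ and satisfies
\[\zeta(gh)=\zeta(g)\cdot{}^{\alpha(g)}\zeta(h),\qquad\beta(g)=\overline{\zeta(g)}\,\alpha(g).\]
Here the bar denotes the image in $P^\omega$, and the superscript denotes the action of $\Gamma_U^\omega$. This is an equivalence relation, and it is invariant under precomposition by $\mathcal A$.

\begin{Claim}\label{lift}
The relation $\sim$ has finitely many classes. Hence the class of the identity is a finite index subgroup of $\mathcal A$.
\end{Claim}

\begin{proof}
Fix a finite presentation of $\mathcal V$ whose generators include the values of $q$ on $\partial B$. The values of $\alpha$ on the generators have finitely many possibilities modulo $P^\omega$. So it suffices to consider those $\alpha$ that agree with a given $\alpha_0$ modulo $P^\omega$. For a generator $g$, put $\zeta_\alpha(g)=s(\alpha(g)\alpha_0(g)^{-1})$.

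Evaluate the relators on the elements $(\zeta_\alpha(g),\alpha_0(g))$ of $\widetilde P^\omega\rtimes\Gamma_U^\omega$. Since $s$ is equivariant, each result is a product of boundedly many values of $s$ and their inverses. This product maps to $1\in P^\omega$. By Lemma \ref{section}, there are finitely many possible results. If $\alpha$ and $\beta$ give the same results, then $g\mapsto\zeta_\beta(g)\zeta_\alpha(g)^{-1}$ extends from the generators to a map $\zeta$ showing that $\alpha\sim\beta$.
\end{proof}

By Claim \ref{lift} and the last argument in Claim \ref{orbifold}, there is $\beta\sim{\rm id}$ whose underlying automorphism $\alpha$ of $V$ makes all the elements $\alpha(q(e))$ move some point as little as we wish. Let $\zeta$ be the map that shows ${\rm id}\sim\beta$. The labels $\zeta(q(\rho))$ define a modular move from $q$ to $q'=\beta\circ q$.

As $q'$ is cohomologous to $\alpha\circ q$, we can now choose points over the vertices of $B$ so that all edges of $B$ are short. In an $\R$-tree, the distance from a point to the nonempty fixed set of a finitely generated group is at most the largest displacement of that point by a generator. So a small change makes our choice parallel along $\partial B$. This completes Step 2.

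\smallskip
\emph{Step 3: joining the pieces.} Each track from Step 1 now carries a parallel family of points of $T$ on each side. These come from the pieces or from the given placement on $\partial A$. They amount to two points fixed by the holonomy of the track. By Lemma \ref{central}, one bend makes all rungs of the track arbitrarily short, and it does not affect the pieces. Each rung of $A$ is a union of a fixed number of rungs of tracks and pieces. This proves the first assertion.

\smallskip
\emph{Step 4: the case $\Gamma=\Gamma_0$.} Every track inside $A$ is now embedded in $X$, so only the modular moves need attention. By (F7), $V$ is torsion-free, and so it is the fundamental group of a compact surface $O$. Dehn twists about two-sided curves generate a finite index subgroup of the mapping class group of $O$; see \cite{St} for the non-orientable case. So we may choose $\beta$ to induce a product of such twists.

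A twist about a curve $c$ is defined by a cyclic splitting of $V$, in which the holonomy groups of $\partial B$ are elliptic. Resolve this splitting by tracks inside $B$, as in Step 1. Bending along them by conjugates of $c^{\pm1}$ realizes the twist. In this way we reach a cocycle that is cohomologous to $q'$ and equals it on $\partial B$. The change of frames between the two is parallel along $\partial B$, so bends along the collars of $\partial B$ take us to $q'$.

All labels used so far lie in $V$, so they fix each boundary component of $U$. They can therefore be lifted by the section of Lemma \ref{section} for the group $\Mod(S)$. The resulting surgery differs from the modular move by a cocycle on $(B,\partial B)$ whose values are multitwists about $\partial U$. This cocycle is a combination of finitely many fixed integral cocycles, with multitwists as coefficients. Each of these is dual to a union of tracks, so finitely many further bends remove the difference. When $U=S$, no lifting is needed and all labels lie in $\Gamma_0^\omega$.
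\end{proof}

\section{Main theorem and proof}

For a level $k$, put $m_k(x,y)=\sum t_U(x,y)$, where the sum is over all domains of level $k$. This is an invariant pseudo-metric. A domain $U$ is \emph{active} for $(x,y)$ if $t_U(x,y)>0$. In that case $d_U(x,y)$ is unbounded. If $x$ and $y$ are moderate, then $U$ is moderate, by (F5).

Two different domains of the same level are disjoint or overlapping. For overlapping active domains $U,W$ of the same level, write $U<W$ if $d_W(x,\partial U)$ is bounded. By (F3), this is equivalent to $d_U(y,\partial W)$ being bounded, and exactly one of $U<W$ and $W<U$ holds. This is the time order of \cite{MM2}. It is reversed when $x$ and $y$ are exchanged.

The order is transitive. If $U<W<W'$, then $d_W(\partial U,\partial W')$ is unbounded. So $U$ overlaps $W'$, and (F3) bounds $d_{W'}(\partial U,\partial W)$ and hence $d_{W'}(x,\partial U)$.

Let $a$ be a moderate cocycle with values in $\Gamma^\omega$, and suppose that $D(o,a(e)o)=0$ for the edges of $X_0$. We use the same letter for a vertex of $X$ and for the marking $o$ in the fiber over it. Thus an edge $xy$ gives the pair of markings $(x,y)=(o,a(xy)o)$.

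\begin{lemma}\label{patch}
For each level $k$ and each $\eps>0$ there is a patch $A$, carrying a moderate domain of level $k$ and a placement, with the following properties on every edge $xy$.
\begin{enumerate}
\item The rungs on $xy$ carry distinct active domains $U_1,\dots,U_r$, in an order that extends $<$.
\item The placement at the two ends of the $i$-th rung is given by the images of $x$ and $y$ in $T_{U_i}$.
\item $m_k(x,y)-\sum_it_{U_i}(x,y)<\eps$.
\end{enumerate}
If $\Gamma=\Gamma_0$, each component of $A$ is embedded.
\end{lemma}

\begin{proof}
We first build a possibly infinite complex. It has one rung for each edge and each level $k$ domain active on that edge. There are no rungs on $X_0$, by Lemma \ref{formula}. A domain that is active on one side of a triangle is active on at least two sides. We join the corresponding rungs by a tile. The points in (2) are parallel along the boundary, because $t_U$ vanishes on a side where $U$ is not active.

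Suppose that overlapping domains $U,W$ both have tiles in a triangle $xyw$. Apply (F3) at the three vertices. After renaming, we may assume that $d_W(y,\partial U)$ and $d_W(w,\partial U)$ are bounded. Then $W$ is not active on $yw$. So it is active on $xy$ and $xw$, and $d_W(x,\partial U)$ is unbounded. Therefore:
\begin{quote}
$(*)$ the tile of $W$ is a quadrilateral that cuts off the corner $x$, and $W<U$ on each of $xy$ and $xw$ on which $U$ is active.
\end{quote}

In particular, the hexagonal tiles in a triangle carry pairwise disjoint domains, so there are finitely many hexagons in all. The two rungs of a quadrilateral have equal length. By Lemma \ref{formula}, only finitely many rungs have a given positive length. Hence every component is finite after the hexagons are removed, and so every component of the whole complex is finite.

By Lemma \ref{formula} again, some finite union $A$ of components satisfies (3). Place its rungs along the edges as in (1). By $(*)$, tiles that carry overlapping domains do not meet. So the domains form a domain over $A$. If $\Gamma=\Gamma_0$, two tiles of one component in the same triangle carry different domains in one $\Gamma_0^\omega$-orbit. These overlap by (F7), so the tiles do not meet.
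\end{proof}

The next lemma shows that shortening at one level does not disturb the higher levels.

\begin{lemma}\label{estimate}
Let $U_1,\dots,U_r$ be distinct domains of level $k$, active for $(x,y)$ and listed in an order that extends $<$. Let $z_i$ be supported in $U_i$, and put $y'=z_1\cdots z_ry$. Then $m_j(x,y')\le m_j(x,y)$ for $j>k$, and
\[m_k(x,y')\le m_k(x,y)-\sum_it_{U_i}(x,y)+\sum_it_{U_i}(x,z_iy).\]
\end{lemma}

\begin{proof}
We use induction on $r$. Put $U=U_1$. Choose a marking $x_1$ that contains $\partial U$ and has coarsely the same projection as $x$ to every domain not cut by $\partial U$. Obtain $y_1$ from $x_1$ by replacing its part in $U$ by the projection of $y$.

Let $W\ne U$ have level at least $k$. Then $W$ is disjoint from $U$ or is cut by $\partial U$. In the first case, $x_1$, $y_1$ and $z_1y_1$ all project to within bounded distance of $x$ in $C(W)$. In the second case they all project near $\partial U$. Moreover $\partial U$ then projects near $[x,y]$, by (F3) if $W$ overlaps $U$, and by (F2) if $U\subset W$. In both cases Lemma \ref{tree} gives
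\[t_W(x,x_1)+t_W(y_1,y)=t_W(x,y),\qquad t_W(x_1,z_1y_1)=0.\]
For $U$ itself, we have $t_U(x,x_1)=t_U(y_1,y)=0$ and $t_U(x_1,z_1y_1)=t_U(x,z_1y)$.

For $i>1$, either $U_i$ is disjoint from $U$ or $U<U_i$. In both cases $d_{U_i}(x,y_1)$ is bounded. So $U_2,\dots,U_r$ are active for $(y_1,y)$, with the same time order, and $t_{U_i}(y_1,\cdot)=t_{U_i}(x,\cdot)$. The triangle inequality and invariance give
\[m_j(x,y')\le m_j(x,x_1)+m_j(x_1,z_1y_1)+m_j(y_1,z_2\cdots z_ry).\]
Apply the inductive hypothesis to the last term, and sum the identities above over $W$.
\end{proof}

\begin{proposition}\label{shrink}
For every $\eps>0$, a finite sequence of moves carries $a$ to a cocycle $a'$ with values in $\Gamma^\omega$ such that $D(o,a'(e)o)<\eps$ for every edge $e$. If $\Gamma=\Gamma_0$, the moves can be taken to be bends along embedded tracks, with labels in $\Gamma_0^\omega$ whenever the domain is $S$.
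\end{proposition}

\begin{proof}
Fix $\eta>0$. We treat the levels in decreasing order, from the level of $S$ down to $0$. At level $k$, apply Lemma \ref{patch} to the current cocycle, with error $\eta$. Then use Lemma \ref{key} to make the total length of the rungs on each edge less than $\eta$. The new cocycle is again moderate, takes values in $\Gamma^\omega$, and is unchanged on $X_0$.

By Lemma \ref{local}, on an edge $xy$ the marking $y$ has been replaced by $z_1\cdots z_ry$, with $z_i$ supported in $U_i$. The new length of the $i$-th rung is $t_{U_i}(x,z_iy)$. By Lemma \ref{estimate}, we now have $m_k<2\eta$ on every edge, and $m_j$ has not increased for any $j>k$.

After level $0$, every $m_j$ is less than $2\eta$ on every edge. Lemma \ref{formula} gives $D<\kappa\eta$ on every edge.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
We return to ordinary cocycles with values in $\Gamma$. If $\Gamma=\Mod(S)$, allow all moves. If $\Gamma=\Gamma_0$, allow only bends along embedded tracks, with label in $\Gamma_0$ if the domain is $S$. Enumerate the types of allowed moves.

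We claim that there is an $N$ with the following property. Every $\Gamma$-valued cocycle with $\|a\|>N(1+\|a\|_0)$ can be carried, by at most $N$ allowed moves of the first $N$ types, to a $\Gamma$-valued cocycle of norm at most $\|a\|/2$.

If not, choose a counterexample $a_n$ for each $N=n$, and put $\lambda_n=\|a_n\|$. Then $\lambda_n\to\infty$, the cocycle $a=(a_n)$ is moderate, and $\|a_n\|_0/\lambda_n\to0$. Apply Proposition \ref{shrink} with $\eps$ small. Since $\M(S)$ is quasi-isometric to $\Mod(S)$, we get a fixed finite sequence of types whose moves halve the norm of $a_n$ for $\omega$-almost every $n$. For large $n$, this contradicts the choice of $a_n$.

Moves do not change $\|a\|_0$. So we can apply the claim repeatedly, and after at most $1+\log_2(2+\|a\|)$ rounds the norm is at most $N(1+\|a\|_0)$. Combining the lists for the two choices of $\Gamma$ finishes the proof.
\end{proof}

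\section{Applications}

\begin{proof}[Proof of Corollary \ref{bending}]
Choose a connected complex $X$ with $\pi_1X=G$, and let $X_0$ be empty. A homomorphism $f\colon G\to\Gamma_0$ gives a cocycle that is trivial on a maximal tree and has norm $O(\|f\|)$. The Main Theorem carries it to one of the finitely many cocycles of norm at most $K$, using finitely many embedded tracks.

An embedded track $\tau$ defines a one-edge splitting of $G$ over the image of $\pi_1\tau$. Up to conjugacy, a bend along $\tau$ is a bend along this splitting. If the splitting is trivial, the bend does not change the conjugacy class, and we discard it. Now reverse the sequence of bends.
\end{proof}

To see that $\Gamma_0$ cannot be replaced by $\Mod(S)$, suppose that an element $h$ of order $3$ cyclically permutes three disjoint curves, with Dehn twists $T_1,T_2,T_3$. For $k\ge1$, the elements $h$ and $T_1^kT_2^{-k}$ generate a copy of the triangle group $\Z^2\rtimes\Z/3$. These embeddings are pairwise non-conjugate. But the triangle group has no nontrivial splitting, because it is generated by two torsion elements whose product is a torsion element. In the Main Theorem, these homomorphisms are shortened by bends along tracks that cross themselves.

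\begin{proof}[Proof of Corollary \ref{linear}]
Let $X$ be a triangulated presentation complex for
\[\langle x_1,\dots,x_m,c_1,\dots,c_l\mid\Sigma\rangle,\]
and let $X_0$ be the union of the loops $c_j$. A solution of the system gives a cocycle $a$ that takes the value $c_j$ on one edge of the $j$-th loop and is trivial on the other edges of $X_0$. The Main Theorem gives a cocycle $a'$ that agrees with $a$ on $X_0$ and satisfies $\|a'\|\le K(1+\max_j|c_j|)$. The holonomies of $a'$ around the loops $x_i$ solve the same system. Each is a product of a fixed number of values of $a'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
Let $G_0$ be the intersection of the kernels of all homomorphisms from $G$ to the finite group $\Mod(S)/\Gamma_0$. It is a normal subgroup of finite index, and $f(G_0)\subset\Gamma_0$ for every $f$. Let $C_1,\dots,C_r$ be the edge groups of the splittings of $G_0$ given by Corollary \ref{bending}.

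Suppose that $f(G_0)$ and all the $f(C_i)$ have finite centralizer. Consider the bends that shorten $f|_{G_0}$ in the proof of the Main Theorem, and suppose that one of them changes the conjugacy class. The first such bend has a nontrivial label that centralizes a conjugate of some $f(C_i)$. If its domain is $S$, the label lies in $\Gamma_0$ and so has infinite order. Otherwise this conjugate of $f(C_i)$ preserves a proper domain, and commutes with the product of the Dehn twists about its boundary curves. Both cases are impossible.

So $f|_{G_0}$ lies in one of finitely many conjugacy classes. Finally, if $f'$ agrees with $f$ on $G_0$, then $f'(g)^{-1}f(g)$ lies in the finite centralizer of $f(G_0)$ for every $g\in G$. Since $G$ is finitely generated, there are finitely many such $f'$.
\end{proof}

\end{document}
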